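\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ns}[1]{\norm{#1}^2}
\newcommand{\br}[1]{\left\langle #1\right\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\nab}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

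\title[Rotating ideal fluids with wall friction]{Global stability of rigid rotation for an ideal fluid with friction near the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional incompressible Euler equations in a uniformly rotating container of arbitrary smooth shape. The only dissipation is a linear friction, which may be arbitrarily weak and confined to an arbitrarily thin layer along the wall. For initial data small in $H^5$, we prove that the solution is global and returns to rigid rotation, at an algebraic rate that is optimal up to an arbitrarily small loss in the exponent. We also prove that the inviscid limit with the Navier boundary condition holds uniformly for all time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem in the rotating frame}

An ideal incompressible fluid fills a bounded connected open set $\Omega\subset\R^3$ with $C^\infty$ boundary. The container turns about the $x_3$-axis with constant angular velocity $\varpi/2>0$. In the frame of the container, the velocity $u$ and the reduced pressure $p$ obey
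\begin{equation}\label{euler}
\begin{cases}
\dt u+u\cdot\nab u+\varpi\, e_3\times u+a(x)u+\nab p=0&\text{in }\Omega\\
\diverge u=0&\text{in }\Omega\\
u\cdot n=0&\text{on }\p\Omega\\
u\vert_{t=0}=u_0,
\end{cases}
\end{equation}
where $n$ is the outer unit normal. Rigid rotation is the solution $u=0$. The term $a(x)u$ describes the drag of a porous lining, or the sponge layer of a numerical model. Our hypotheses on the friction coefficient $a\ge0$ are
\begin{equation}\label{hyp}
a>0\text{ on }\p\Omega,\quad\text{and}\quad a^\kappa\in C^\infty(\bar\Omega)\text{ for every }\kappa>0.
\end{equation}
The second condition asks that $a$ vanish gently. For example, let $\phi\in C^\infty(\bar\Omega)$ be positive on $\p\Omega$, let $a_0>0$, and put $a=a_0e^{-1/\phi}$ where $\phi>0$ and $a=0$ elsewhere. Thus $a$ can be as small as we like, and its zero set can be any compact subset of $\Omega$. On that set \eqref{euler} is the undamped Euler system. No assumption is made on the symmetry, convexity or topology of $\Omega$.

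\subsection{Projected form of the equations}

The substitution $u(x,t)=\varpi\tilde u(x,\varpi t)$, $a=\varpi\tilde a$ preserves \eqref{hyp} and reduces the problem to $\varpi=1$, which we assume from now on. Let $P$ be the orthogonal projection of $L^2(\Omega;\R^3)$ onto the divergence-free fields tangent to $\p\Omega$, and let $Q=I-P$ be the projection onto gradients. We write $H^r_\sigma=PH^r(\Omega;\R^3)$ and $H^\infty_\sigma=\bigcap_rH^r_\sigma$. With
\begin{equation}
Ju:=e_3\times u,\qquad Lu:=-P(Ju+au),\qquad B(u,w):=P(u\cdot\nab w),
\end{equation}
the system \eqref{euler} reads
\begin{equation}\label{proj}
\dt u+B(u,u)=Lu.
\end{equation}
The operator $L$ is bounded on each $H^r_\sigma$. Solutions of \eqref{proj}, and of its linearization $\dt u=Lu$, satisfy
\begin{equation}\label{L2}
\frac{d}{dt}\int_\Omega\abs{u}^2+2\int_\Omega a\abs{u}^2=0.
\end{equation}

\subsection{Main results}

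For the three-dimensional Euler equations without rotation or friction, smallness of the data only rescales time, and singularities do occur; see Elgindi \cite{El} and Chen and Hou \cite{CH}. Rotation changes the picture because it supports inertial waves, for which we refer to Greenspan \cite{Gr}. Fast rotation prolongs the lifespan, as was shown by Babin, Mahalov and Nicolaenko \cite{BMN} on tori, and by Dutrifoy \cite{Du} and Koh, Lee and Takada \cite{KLT} in $\R^3$. Guo, Pausader and Widmayer \cite{GPW} constructed global solutions in $\R^3$ for small, localized, axisymmetric data, and Ren and Tian \cite{RT} removed the symmetry. These two global results rest on the dispersion of the waves to spatial infinity. A closed container offers no such mechanism. The linear spectral problem then depends delicately on the shape of the wall \cite{Ra}, and waves of this type can be focused onto ever smaller scales \cite{CS,DWZ}.

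It is natural to ask whether dissipation near the wall can take the place of escape to infinity. This is also a question of stabilization by a localized feedback. In two dimensions, where global regularity is not an obstacle, Coron \cite{Co} and Glass \cite{Gl2} stabilized the Euler equations by boundary feedback. In three dimensions Glass \cite{Gl1} proved exact boundary controllability. In all three works the control flushes the fluid out of the domain, whereas in \eqref{euler} a fluid particle need never enter the damped region. Localized damping has been studied for linear waves in \cite{BH,AL,DK}, and for water waves by Alazard \cite{Al} and by Alazard, Marzuola and Wang \cite{AMW}; these results are linear or presuppose a sufficiently regular solution. To our knowledge, global regularity of small solutions to \eqref{euler} has not been proved in any bounded container when $a$ vanishes on an open set. We prove it here for every smooth container.

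We use the notation of Section \ref{notation}. For an integer $s\ge5$ and $0<\theta<1/2$, we define
\begin{equation}
\G_{s,\theta}(T):=\sup_{0\le t\le T}\norm{u(t)}_s+\sup_{0\le t\le T}(1+t)^{\theta s}\norm{u(t)}_0.
\end{equation}
Our first result is the global well-posedness and asymptotic stability.

\begin{thm}\label{gwp}
Assume \eqref{hyp}. There exists $\delta_0=\delta_0(\Omega,a)>0$ such that, for every $u_0\in H^5_\sigma$ with $\norm{u_0}_5\le\delta_0$, the problem \eqref{euler} has a unique solution $u\in C([0,\infty);H^5_\sigma)$.

If moreover $u_0\in H^s$ for an integer $s\ge5$, then $u\in C([0,\infty);H^s_\sigma)$, $\norm{u(t)}_s\to0$ as $t\to\infty$, and for every $0<\theta<1/2$,
\begin{equation}\label{decay}
\norm{u(t)}_r\le C(1+t)^{-\theta(s-r)}\norm{u_0}_s\quad\text{for all }t\ge0\text{ and }0\le r\le s.
\end{equation}
The constant $C$ depends only on $\Omega$, $a$, $s$ and $\theta$.
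\end{thm}

Our second result concerns the viscous problem with the Navier boundary condition,
\begin{equation}\label{ns}
\begin{cases}
\dt u^\nu+u^\nu\cdot\nab u^\nu+Ju^\nu+au^\nu+\nab p^\nu=\nu\Delta u^\nu,\quad\diverge u^\nu=0&\text{in }\Omega\\
u^\nu\cdot n=0,\quad(\mathbb{D}u^\nu\,n+\gamma u^\nu)\times n=0&\text{on }\p\Omega.
\end{cases}
\end{equation}
Here $\mathbb{D}u=\nab u+\nab u^T$, and $\gamma\ge0$ is fixed. By a Leray--Hopf solution we mean a weak solution in $C_w([0,\infty);H^0_\sigma)\cap L^2_{loc}([0,\infty);H^1_\sigma)$ that satisfies the energy inequality starting from $t=0$.

\begin{thm}\label{inviscid}
Let $u$ be a solution given by Theorem \ref{gwp}. For $0<\nu\le1$, every Leray--Hopf solution of \eqref{ns} with data $u^\nu_0\in H^0_\sigma$ satisfies
\begin{equation}\label{rate}
\sup_{t\ge0}\norm{u^\nu(t)-u(t)}_0\le C\big(\norm{u_0^\nu-u_0}_0+\nu^{3/4}\big),
\end{equation}
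where $C$ depends only on $\Omega$, $a$ and $\gamma$.
\end{thm}

\begin{remark}
Only the $H^5$ norm of $u_0$ has to be small, so small $C^\infty$ data decay faster than every power of $t$. Suppose that $a$ vanishes on a ball. Then \eqref{decay} is false for $\theta>1/2$ and $r<s$, by Theorem \ref{sharp}. Without rotation there would be no decay at all, since the ball carries arbitrarily small compactly supported steady flows \cite{Ga}. We do not decide the endpoint $\theta=1/2$, and we make no claim about the frictionless problem $a\equiv0$.
\end{remark}

\begin{remark}
Undoing the scaling, we see that for the friction $\varpi a$ the solution is global whenever $\norm{u_0}_5\le\delta_0\varpi$. This covers any given $u_0\in H^5_\sigma$ once $\varpi$ is large. If $\Omega$ and $a$ are axisymmetric, then the velocity $v$ in the inertial frame solves the Euler equations in $\Omega$ with the force $-a(v-\bar v)$, where $\bar v=\frac\varpi2e_3\times x$. Theorem \ref{gwp} then says that this linear, time-independent feedback makes $\bar v$ asymptotically stable in $H^5$.
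\end{remark}

Let us describe the proof. An inertial wave with wave vector $\xi$ has frequency $\pm\xi_3/\abs{\xi}$. Its group velocity is $O(\abs{\xi}^{-1})$, and it is only $O(\abs{\xi}^{-2})$ when $\xi_1,\xi_2$ stay bounded. Short waves therefore take a long time to reach the friction, and decay can only be bought with derivatives. For this reason we follow the two-tier scheme of Guo and Tice \cite{GT}: a bound for a high norm gives decay of a low norm, and that decay closes the bound for the high norm. Each tier needs its own argument here.

The decay is proved in Section \ref{sec linear}. Its core is the estimate
\begin{equation}\label{intro1}
\norm{u}_0\ls k^{m_N}\norm{(i\tau-L)u}_0+k^{-N}\norm{u}_N\quad\text{for all }\tau\in\R,\ k\ge1,
\end{equation}
in which $m_N\to2$ as $N\to\infty$. The difficult frequencies are those near $\tau=\pm1$. A multiplier of Morawetz type controls only the vertical velocity, which is small for such waves. We show that their horizontal derivatives in the damped region are small in the same proportion. Flatness conditions like \eqref{hyp} were used for the damped wave equation in \cite{BH,AL}, and a Morawetz multiplier was used to obtain sharp rates for that equation in \cite{DK}.

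The high norm is treated in Section \ref{sec global}, where we construct $\E_s\approx\ns{u}_s$ such that
\begin{equation}\label{intro2}
\frac{d}{dt}\E_s\ls\ns{u}_0+\norm{u}_{11/4}\,\E_s.
\end{equation}
In the energy identity for the derivatives of the vorticity, the Coriolis term is a null Lagrangian, so it leaves a contribution only at the wall. That contribution is of top order, and a weak friction cannot absorb it. However, the resolvent problem is elliptic wherever $a>0$, no matter how small $a$ is. This provides a second, nonlocal quadratic form that dissipates the full $H^s$ norm near the wall, and we prove that the convection term costs no derivative in this form either. Since \eqref{intro1} makes both $\ns{u}_0$ and $\norm{u}_{11/4}$ integrable in time, the estimates close.

\subsection{Notation}\label{notation}

The norm and inner product of $H^r(\Omega)$ are $\norm{\cdot}_r$ and $\br{\cdot,\cdot}_r$, and $\br{\cdot,\cdot}=\br{\cdot,\cdot}_0$. For integer $r$ we use the inner product $\sum_{\abs\alpha\le r}\br{\p^\alpha\cdot,\p^\alpha\cdot}$. The spaces are complexified whenever a spectral parameter appears, and inner products are then linear in the first argument. We write $\abs{\nab^jf}^2=\sum_{\abs\alpha=j}\abs{\p^\alpha f}^2$ and $\nab_h=(\p_1,\p_2)$. We fix
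\[
\rho:=11/4,\quad\text{so that }H^\rho(\Omega)\subset W^{1,\infty}(\Omega).
\]
The constants $C,c>0$, and those implicit in $\ls$, $\approx$ and $O(\cdot)$, may depend on $\Omega$, $a$, $\gamma$ and the indices $s,N,\theta$. They never depend on the solution, on time, or on the parameters $\tau,k,\nu$.

\section{Preliminaries}

\subsection{Analytic tools}

\subsubsection{The wall layer}
Fix $d>0$ so small that $U:=\{x\in\Omega:\dist(x,\p\Omega)<d\}$ is a smooth collar and $a>0$ on $\bar U$. There is one component $U_\ell$ of $U$ for each component of $\p\Omega$. Fix $\chi\in C^\infty(\bar\Omega)$ with
\begin{equation}
\chi=1\text{ where }\dist(x,\p\Omega)\le d/3,\qquad\chi=0\text{ where }\dist(x,\p\Omega)\ge2d/3.
\end{equation}
Fix also $a_1\in C^\infty(\bar\Omega)$ with $a_1>0$ on $\bar\Omega$ and $a_1=a$ on $\supp\chi$.

\subsubsection{Classical estimates}

\begin{lem}\label{classical}
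Let $j\ge1$ be an integer.
\begin{enumerate}
\item For scalar functions, $\norm{\nab\pi}_j\ls\norm{\Delta\pi}_{j-1}+\norm{\p_n\pi}_{H^{j-1/2}(\p\Omega)}$. The projections $P,Q$ are bounded on $H^r$ for all $r\ge0$, and the spaces $H^r_\sigma$ form an interpolation scale.
\item If $V\cdot n=0$ on $\p\Omega$, then
\begin{equation}\label{divcurl}
\norm{V}_j\ls\norm{\nab^{j-1}\curl V}_0+\norm{\nab^{j-1}\diverge V}_0+\norm{V}_0.
\end{equation}
\item For $\abs\alpha\le j$,
\begin{equation}\label{moser}
\begin{split}
\norm{fg}_j&\ls\norm{f}_{L^\infty}\norm{g}_j+\norm{f}_j\norm{g}_{L^\infty},\\
\norm{\p^\alpha(fg)-f\p^\alpha g}_0&\ls\norm{\nab f}_{L^\infty}\norm{g}_{j-1}+\norm{f}_j\norm{g}_{L^\infty}.
\end{split}
\end{equation}
\item If $h\in C_c^\infty(U)$ has mean zero on each $U_\ell$, then there is $w\in C_c^\infty(U)$ with $\diverge w=h$ and $\norm{w}_j\ls\norm{h}_{j-1}$ for every $j\ge1$.
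\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (2) see \cite{BB,Te}; the statements for fractional $r$ follow by interpolation, because $P$ is a common bounded projection. The inequalities in (3) are Moser's and follow from the Gagliardo--Nirenberg inequalities. Part (4) is Bogovski\u{\i}'s theorem \cite[Section III.3]{Gal}.
\end{proof}

\subsubsection{Weighted interpolation}
Writing $a$ as a high power of one of its smooth roots, we obtain from \eqref{hyp} that
\begin{equation}\label{flat}
a+\abs{\nab\sqrt a}^2+\abs{\nab^2a}\le C_\kappa a^{1-\kappa}\quad\text{for every }0<\kappa<1.
\end{equation}
Given an integer $s\ge5$, we set
\begin{equation}\label{Ydef}
b:=a^{1/(2s)}\in C^\infty(\bar\Omega),\qquad Y_j=Y_j(u):=\sum_{i=0}^j\norm{b^i\nab^iu}_0\quad\text{for }0\le j\le s.
\end{equation}
Note that $\norm{u}_{H^j(U)}\ls Y_j$, and that $\abs{\nab^i(b^l)}\ls b^{l-i}$ for integers $0\le i\le l\le2s$.

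\begin{lem}\label{interp}
For every $\ep>0$ and $u\in C^\infty(\bar\Omega)$, we have $Y_{s-1}\le\ep Y_s+C_\ep\norm{u}_0$.
\end{lem}
\begin{proof}
Let $1\le j\le s-1$. One integration by parts gives
\[
\ns{b^j\nab^ju}_0\ls Y_{j-1}Y_{j+1}+\norm{\nab^{j-1}u}_{L^2(\p\Omega)}\norm{\nab^ju}_{L^2(\p\Omega)}.
\]
By the trace inequality $\ns{f}_{L^2(\p\Omega)}\ls\norm{f}_{L^2(U)}\norm{f}_{H^1(U)}$, the last term is $O(Y_j\sqrt{Y_{j-1}Y_{j+1}})$. Hence $Y_j^2\ls Y_{j-1}Y_{j+1}$. Induction on $j$ now gives $Y_j\le\ep Y_{j+1}+C_\ep Y_0$ for every $\ep>0$.
\end{proof}

\subsection{Transport estimates}

In the rest of this section $s\ge5$ is an integer, and
\[
\N(u,w):=\norm{u}_\rho\norm{w}_s+\norm{u}_s\norm{w}_\rho.
\]

\begin{lem}\label{transport}
Let $u,w\in H^\infty_\sigma$ be real, and let $M\in C^\infty(\bar\Omega;\R^{3\times3})$. Then
\begin{align}
\abs{\br{B(u,w),w}_s}&\ls\N(u,w)\norm{w}_s,\label{T1}\\
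\norm{B(u,PMw)-PMB(u,w)}_s&\le C_M\,\N(u,w).\label{T2}
\end{align}
\end{lem}
\begin{proof}
Write $Q(u\cdot\nab w)=\nab\pi$, and extend $n$ smoothly to $\bar\Omega$. Since $u$ and $w$ are divergence-free and tangent to the wall,
\[
\Delta\pi=\sum_{i,j}\p_iu_j\p_jw_i\ \text{ in }\Omega,\qquad\p_n\pi=-(u\cdot\nab n)\cdot w\ \text{ on }\p\Omega.
\]
Parts (1) and (3) of Lemma \ref{classical} therefore give
\begin{equation}\label{Qest}
\norm{Q(u\cdot\nab w)}_s\ls\N(u,w).
\end{equation}
Together with \eqref{moser} and $\br{u\cdot\nab\p^\alpha w,\p^\alpha w}=0$, this proves \eqref{T1}.

Next write $QMw=\nab\varphi$. Then
\[
B(u,PMw)-PMB(u,w)=P\big((u\cdot\nab M)w\big)+PMQ(u\cdot\nab w)-P(u\cdot\nab\nab\varphi).
\]
The first two terms are controlled by \eqref{moser} and \eqref{Qest}. The curl of $P(u\cdot\nab\nab\varphi)$ equals $\sum_j\nab u_j\times\p_j\nab\varphi$. Hence \eqref{divcurl} and \eqref{moser} yield
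\[
\norm{P(u\cdot\nab\nab\varphi)}_s\ls\norm{\nab u}_{L^\infty}\norm{\nab\varphi}_s+\norm{u}_s\norm{\nab^2\varphi}_{L^\infty}.
\]
Since $\norm{\nab\varphi}_r\le C_M\norm{w}_r$ for $r=\rho$ and $r=s$, we obtain \eqref{T2}.
\end{proof}

\begin{lem}\label{local}
For $u_0\in H^\infty_\sigma$, the problem \eqref{proj} has a smooth solution on a maximal interval $[0,T^*)$, and $\norm{u(t)}_5$ is unbounded on this interval if $T^*<\infty$. Any two solutions $u,u'\in C([0,T];H^5_\sigma)$ satisfy
\begin{equation}\label{stab}
\norm{u(t)-u'(t)}_0\le\norm{u(0)-u'(0)}_0\exp\Big(C\int_0^t\norm{u}_\rho\Big).
\end{equation}
\end{lem}
\begin{proof}
For $L=0$ this is the classical local theory \cite{Te,KL}. The Galerkin construction there is unaffected by a linear term that is bounded on every $H^r_\sigma$. It gives an $H^s$ solution for a time depending only on $\norm{u_0}_s$. By \eqref{T1} we have $\frac{d}{dt}\ns{u}_s\ls(1+\norm{u}_\rho)\ns{u}_s$, so the lifespan does not depend on $s$. The bound \eqref{stab} is the $L^2$ energy estimate for $u-u'$.
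\end{proof}

\subsection{The uniformly damped problem}

Let $L_1:=-P(J+a_1)$. The next lemma uses the classical fact that the Poincar\'e equation for the pressure is elliptic at complex frequencies; see \cite{Gr,Ra}.

\begin{lem}\label{expo}
For $0\le r\le s$ and $t\ge0$, we have $\norm{e^{tL_1}w}_r\ls e^{-ct}\norm{w}_r$ on $H^r_\sigma$.
\end{lem}
\begin{proof}
Let $c_0=\min a_1>0$ and $\re\lambda>-c_0$. Since $J$ is skew-symmetric, the matrix $A=(\lambda+a_1+J)^{-1}$ is smooth on $\bar\Omega$ and
\[
\re(A\xi\cdot\bar\xi)=(\re\lambda+a_1)\abs{A\xi}^2\ge c_\lambda\abs\xi^2\quad\text{for }\xi\in\mathbb{C}^3.
\]
Given $f\in H^s_\sigma$, the Lax--Milgram theorem provides $p\in H^1$ with $\br{A\nab p,\nab\varphi}=\br{Af,\nab\varphi}$ for all $\varphi\in H^1$. This is a coercive conormal problem with smooth coefficients, so $p\in H^{s+1}$ by \cite[Chapter 4]{Mc}. Then $w=A(f-\nab p)$ lies in $H^s_\sigma$ and solves $(\lambda-L_1)w=f$. It is the only solution, because $\re\br{(\lambda-L_1)w,w}\ge(\re\lambda+c_0)\ns{w}_0$.

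Thus the spectrum of the bounded operator $L_1$ on $H^s_\sigma$ lies in $\{\re\lambda\le-c_0\}$. The Cauchy integral formula for $e^{tL_1}$ proves the case $r=s$ with $c=c_0/2$. The case $r=0$ follows from the energy identity, and the remaining cases by interpolation.
\end{proof}

We now introduce the Lyapunov form of this semigroup on the real space $H^s_\sigma$:
\begin{equation}\label{form}
[w,w']:=\int_0^\infty\br{e^{tL_1}w,e^{tL_1}w'}_s\,dt.
\end{equation}

\begin{lem}\label{lyap}
For real $u,w,w'\in H^\infty_\sigma$,
\begin{equation}
\abs{[w,w']}\ls\norm{w}_s\norm{w'}_s,\qquad2[L_1w,w]=-\ns{w}_s,\qquad\abs{[B(u,w),w]}\ls\N(u,w)\norm{w}_s.
\end{equation}
\end{lem}
\begin{proof}
The first assertion follows from Lemma \ref{expo}, and the second by integrating $\frac{d}{dt}\ns{e^{tL_1}w}_s$. For the third, let $w(t)=e^{tL_1}w$, so that $\N(u,w(t))\ls e^{-ct}\N(u,w)$. Differentiating $e^{(t-t')L_1}B(u,w(t'))$ in $t'$, we find
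\[
B(u,w(t))-e^{tL_1}B(u,w)=\int_0^te^{(t-t')L_1}\big\{B(u,L_1w(t'))-L_1B(u,w(t'))\big\}\,dt'.
\]
By \eqref{T2} with $M=J+a_1$, the right side is $O(te^{-ct}\N(u,w))$ in $H^s$. Applying \eqref{T1} to $w(t)$, we conclude that
\[
\abs{\br{e^{tL_1}B(u,w),w(t)}_s}\ls(1+t)e^{-2ct}\N(u,w)\norm{w}_s,
\]
and we integrate in $t$.
\end{proof}

\section{Decay for the linear problem}\label{sec linear}

In this section we prove that $e^{tL}$ gains almost half a power of $t$ for each derivative of the data.

\subsection{The resolvent estimate}

\begin{prop}\label{resolvent}
Let $N\ge5$ be an integer and $m_N:=2N^2/(N-1)^2$. For all $\tau\in\R$, $k\ge1$ and complex $u\in H^N_\sigma$,
\begin{equation}\label{res}
\norm{u}_0\le Ck^{m_N}\norm{(i\tau-L)u}_0+k^{-N}\norm{u}_N.
\end{equation}
\end{prop}
\begin{proof}
By density and homogeneity we may take $u\in H^\infty_\sigma$ with $\norm{u}_0=1$. Set
\[
f:=(i\tau-L)u,\qquad\eta:=\norm{f}_0,\qquad\beta:=\eta^{1-1/N}.
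\]
The estimate is trivial if $\norm{u}_N\ge k^N$, and also if $\abs\tau$ is large, since $L$ is bounded. We may therefore assume $\norm{u}_N\le k^N$ and $\abs\tau\ls1$, and it suffices to prove
\begin{equation}\label{goal}
\beta\gtrsim k^{-2N/(N-1)}.
\end{equation}
In doing so we may also assume that
\begin{equation}\label{small}
k^2\beta\le c_1
\end{equation}
for a small constant $c_1\in(0,1)$ of our choice, since otherwise \eqref{goal} holds. In particular $\eta\le\beta\le c_1$.

\emph{Step 1: removal of the wall.}
There is a smooth $p$ with $i\tau u+Ju+au+\nab p=f$. Pairing this with $u$ and taking the real part, we get $\ns{\sqrt au}_0\le\eta$. Hence
\[
\norm{u}_{L^2(U)}+\norm{\nab p}_{L^2(U)}\ls\sqrt\eta.
\]
Since $\norm{f}_N\ls k^N$, interpolation and \eqref{small} give $\norm{f}_1\ls k\beta\le\sqrt\beta$.

We have $\int_{U_\ell}u\cdot\nab\chi=\int_{U_\ell}\diverge(\chi u)=0$, so Lemma \ref{classical} provides $w\in C_c^\infty(U)$ with $\diverge w=u\cdot\nab\chi$. Let $p_*$ be the function on $U$ that equals, on each $U_\ell$, the mean of $p$ over $U_\ell$. Define
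\[
v:=(1-\chi)u+w,\qquad q:=(1-\chi)p+\chi p_*,\qquad R:=(i\tau+J+a)w-(p-p_*)\nab\chi.
\]
Then $v$ and $\nab q$ belong to $C_c^\infty(\Omega)$, $\diverge v=0$, and
\begin{equation}\label{veq}
i\tau v+Jv+\nab q=g:=(1-\chi)f+R-av.
\end{equation}
The field $R$ is supported in $U$. By Poincar\'e's inequality on each $U_\ell$ and the bound $\norm{w}_1\ls\sqrt\eta$, it satisfies $\norm{R}_1\ls\sqrt\eta$. For small $c_1$ we also have
\[
\tfrac12\le\norm{v}_0\le2,\qquad\norm{v}_N\ls k^N,\qquad\ns{\sqrt av}_0\ls\eta.
\]
H\"older's inequality and \eqref{flat} with $\kappa=1/N$ give
\begin{equation}\label{E1}
\int_\Omega\big(a+\abs{\nab\sqrt a}^2+\abs{\nab^2a}\big)\abs{v}^2\ls\beta.
\end{equation}
Since $\sqrt a$ is smooth, we can interpolate both $v$ and $\sqrt av$ between $L^2$ and $H^N$. With \eqref{E1}, this yields
\begin{equation}\label{E2}
\norm{\nab v}_0\ls k,\qquad\norm{\sqrt a\,\nab v}_0\ls k\sqrt\beta.
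\end{equation}
Because $a\gtrsim1$ on $U$, the form of $g$ shows that
\begin{equation}\label{E3}
\ns{g}_0\ls\beta,\qquad\int_\Omega\abs g\abs V\ls\beta\norm{V}_0+\sqrt\beta\norm{\sqrt aV}_0\quad\text{for every }V\in L^2.
\end{equation}
Finally, let $\omega=\curl v$. Since $\curl(Jv)=-\p_3v$, the curl of \eqref{veq} can be written in the two forms
\begin{equation}\label{vort}
i\tau\omega-\p_3v=\curl g,\qquad(i\tau+a)\omega=\p_3v+G,
\end{equation}
where $G=\curl((1-\chi)f+R)-\nab a\times v$ satisfies $\norm{G}_0\ls\sqrt\beta$.

\emph{Step 2: exclusion of low frequencies.}
We pair the first equation in \eqref{vort} with $x_3v$ and take the real part. We have $-\re\br{\p_3v,x_3v}=\frac12\ns{v}_0$. Moreover $\curl(x_3v)=x_3\omega+Jv$, which gives $2i\im\br{\omega,x_3v}=\br{v,Jv}$. Therefore, by \eqref{E2} and \eqref{E3},
\[
\tfrac12(1-\abs\tau)\ns{v}_0\le\abs{\br{g,\curl(x_3v)}}\ls k\beta\le c_1.
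\]
For small $c_1$ this forces
\begin{equation}\label{tau}
\abs\tau\ge1/2.
\end{equation}

\emph{Step 3: the size of the vertical velocity.}
Set $y:=\norm{v_3}_0$ and $\Lambda:=ky^{1-1/N}$. The matrix $H=-iJ$ is Hermitian, $H^2$ is the projection onto the horizontal components, and $H^3=H$. Equation \eqref{veq} reads $i(\tau+H)v+\nab q=g$. Pairing it with $v$ and using \eqref{E3}, we obtain
\[
\br{Hv,v}=-\tau\ns{v}_0+O(\beta).
\]
The field $H\nab q$ is divergence-free and compactly supported, so $\br{H\nab q,\nab q}=0$. We substitute $\nab q=g-i(\tau+H)v$ and use $H(\tau+H)^2=(1+\tau^2)H+2\tau H^2$ together with \eqref{E3}. The result is
\[
(1+\tau^2)\br{Hv,v}+2\tau\big(\ns{v}_0-y^2\big)=O(\beta).
\]
By \eqref{tau}, these two relations give $(1-\tau^2)\ns{v}_0=2y^2+O(\beta)$. Thus
\begin{equation}\label{equi}
\abs{1-\tau^2}\ls y^2+\beta.
\end{equation}

The third component of the second equation in \eqref{vort} gives $\abs{\omega_3}\le2(\abs{\p_3v_3}+\abs G)$. Also $\p_1v_1+\p_2v_2=-\p_3v_3$. The two-dimensional div--curl identity on horizontal planes, followed by interpolation, now shows that
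\[
\norm{\nab_hv}_0\ls\norm{\nab v_3}_0+\sqrt\beta\ls\Lambda+\sqrt\beta.
\]
On the other hand $\frac12\le\norm{v}_0\ls\norm{\nab_hv}_0$, since $v\in C_c^\infty(\Omega)$. Recalling that $y\le2$, we conclude for small $c_1$ that
\begin{equation}\label{Lambda}
1+ky+\norm{\nab_hv}_0\ls\Lambda.
\end{equation}

\emph{Step 4: horizontal derivatives in the damped region.}
Set $Z:=\norm{\sqrt a\,\nab_hv}_0$ and $W:=\norm{a\nab v}_0$. We use the pointwise identities
\begin{align}
\abs{\nab v}^2-\abs\omega^2&=\sum_{i,j}\p_i\p_j(v_j\bar v_i),\label{id1}\\
\re(\p_3v\cdot\bar\omega)&=\re\big\{\p_3(v_1\p_2\bar v_3-v_2\p_1\bar v_3)+\p_1(v_2\p_3\bar v_3)-\p_2(v_1\p_3\bar v_3)\big\}.\label{id2}
\end{align}
Integrating \eqref{id1} against $a$ and against $a^2$, and using \eqref{E1}, we get
\begin{equation}\label{wcurl}
\ns{\sqrt a\,\omega}_0=Z^2+\ns{\sqrt a\,\p_3v}_0+O(\beta),\qquad\ns{a\omega}_0=W^2+O(\beta).
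\end{equation}
Incompressibility gives $\abs{\nab v_3}\ls\abs{\nab_hv}$, and $\nab a=2\sqrt a\,\nab\sqrt a$. Hence \eqref{id2} and \eqref{E1} imply
\[
\abs{\re\br{\p_3v,a\omega}}\ls\int_\Omega\abs{\nab a}\abs v\abs{\nab_hv}\ls\sqrt\beta\,Z.
\]
We pair the second equation in \eqref{vort} with $a\omega$ and take the real part. This gives $\ns{a\omega}_0\ls\sqrt\beta Z+\sqrt\beta\norm{a\omega}_0$, so that
\begin{equation}\label{West}
W^2\ls\sqrt\beta\,Z+\beta.
\end{equation}
The same equation gives $\tau^2\abs\omega^2\le\abs{\p_3v+G}^2$ pointwise. Integrating this against $a$, we find
\[
\tau^2\ns{\sqrt a\,\omega}_0\le\ns{\sqrt a\,\p_3v}_0+C\sqrt\beta\,W+C\beta.
\]
By \eqref{wcurl} and \eqref{West}, it follows that
\[
\tau^2Z^2\le(1-\tau^2)\ns{\sqrt a\,\p_3v}_0+C\sqrt\beta\,Z+C\beta.
\]
We absorb the term $C\sqrt\beta Z$ by means of \eqref{tau}. Then \eqref{equi}, \eqref{E2}, \eqref{small} and \eqref{Lambda} give
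\begin{equation}\label{Zest}
Z^2\ls(y^2+\beta)k^2\beta+\beta\ls(k^2y^2+1)\beta\ls\Lambda^2\beta.
\end{equation}

\emph{Step 5: the multiplier.}
Let $X=x_1\p_1+x_2\p_2+1$ and $V=Xv+v_3e_3$. The field $V$ is compactly supported and
\[
\diverge V=X\diverge v+\p_1v_1+\p_2v_2+\p_3v_3=0,
\]
so $\br{\nab q,V}=0$. The operators $X$ and $i(\tau+H)$ are skew-symmetric and commute, so $\br{i(\tau+H)v,Xv}$ is real. Moreover $\br{i(\tau+H)v,v_3e_3}=i\tau y^2$. Pairing \eqref{veq} with $V$ and taking the imaginary part, we therefore obtain
\[
\tau y^2=\im\br{g,V}.
\]
By \eqref{Lambda}, \eqref{E1} and \eqref{Zest}, we have $\norm{V}_0\ls\Lambda$ and $\norm{\sqrt aV}_0\ls\Lambda\sqrt\beta$. Hence \eqref{tau}, \eqref{E3} and $\Lambda\gtrsim1$ imply
\[
y^2\ls\beta\Lambda\ls\beta\Lambda^2=\beta k^2y^{2-2/N}.
\]
The inequality $\Lambda\gtrsim1$ also says that $y\gtrsim k^{-N/(N-1)}$. Consequently
\[
\beta\gtrsim k^{-2}y^{2/N}\gtrsim k^{-2-2/(N-1)},
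\]
which is \eqref{goal}.
\end{proof}

\subsection{Decay of the semigroup}

We need a rough bound in high norms, namely
\begin{equation}\label{rough}
\ns{e^{tL}u_0}_N\ls(1+t)\ns{u_0}_N\quad\text{for integers }N\ge5.
\end{equation}
It is contained in Proposition \ref{energy} below, whose proof does not use the present section. We pass from \eqref{res} to the time domain by a cutoff and Plancherel's theorem, as in Burq and Zworski \cite{BZ}.

\begin{thm}\label{lindecay}
For every integer $s\ge0$ and $0<\theta<1/2$,
\begin{equation}
\norm{e^{tL}u_0}_0\ls(1+t)^{-\theta s}\norm{u_0}_s\quad\text{for all }t\ge0\text{ and }u_0\in H^s_\sigma.
\end{equation}
\end{thm}
\begin{proof}
Let $N\ge\max\{s,5\}$, $u_0\in H^N_\sigma$ and $u(t)=e^{tL}u_0$. Fix a nonzero $\psi\in C_c^\infty(1,2)$. For $T\ge1$ the function $\psi(t/T)u(t)$ satisfies
\[
(\dt-L)\big(\psi(t/T)u\big)=T^{-1}\psi'(t/T)u.
\]
We apply \eqref{res} to its Fourier transform in time, square, and integrate in $\tau$. The norm $\norm{u(t)}_0$ is nonincreasing by \eqref{L2}. Hence Plancherel's theorem and \eqref{rough} give, for every $k\ge1$,
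\[
\ns{u(2T)}_0\le C_1k^{2m_N}T^{-2}\ns{u(T)}_0+C_1k^{-2N}T\ns{u_0}_N.
\]
Let $\mu=2N/m_N-1$, and fix $0<\ep\le1$ with $2^\mu C_1\ep^2\le1/2$. For $T\ge1/\ep$ we take $k=(\ep T)^{1/m_N}$ and obtain
\[
(2T)^\mu\ns{u(2T)}_0\le\tfrac12T^\mu\ns{u(T)}_0+C\ns{u_0}_N.
\]
Iteration, starting from $T\in[1/\ep,2/\ep]$, gives $\norm{u(t)}_0\ls(1+t)^{-\mu/2}\norm{u_0}_N$. Interpolating with $\norm{u(t)}_0\le\norm{u_0}_0$ proves the assertion with $\theta=\frac1{m_N}-\frac1{2N}$. This number tends to $1/2$ as $N\to\infty$.
\end{proof}

\section{Global theory}\label{sec global}

In the first three subsections, $s\ge5$ is an integer and $u$ is a real smooth solution of \eqref{proj}. We put $\omega=\curl u$ and $w=P(\chi u)$. Recalling \eqref{form}, we define the energy
\begin{equation}
\E_s:=\ns{u}_0+\ns{\nab^{s-1}\omega}_0+K[w,w],
\end{equation}
where $K\ge1$ will be chosen below. The quantities $Y_j=Y_j(u)$ are those of \eqref{Ydef}.

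\subsection{Energy evolution}

We begin with the vorticity.

\begin{prop}\label{interior}
We have
\begin{equation}\label{int}
\frac{d}{dt}\ns{\nab^{s-1}\omega}_0+2\ns{\sqrt a\,\nab^{s-1}\omega}_0\ls\ns{\chi u}_s+Y_{s-1}Y_s+\norm{u}_\rho\ns{u}_s.
\end{equation}
\end{prop}
\begin{proof}
The vorticity solves
\[
\dt\omega+u\cdot\nab\omega-\omega\cdot\nab u+\curl(au)=\p_3u.
\]
We apply $\p^\alpha$ with $\abs\alpha=s-1$ and pair with $\p^\alpha\omega$. By \eqref{moser} and $u\cdot n=0$, the two quadratic terms contribute $O(\norm{u}_\rho\ns{u}_s)$. Since $a=b^{2s}$,
\[
\abs{\br{\p^\alpha\curl(au)-a\p^\alpha\omega,\p^\alpha\omega}}\ls\sum_{j=1}^s\int_\Omega b^{s-j}\abs{\nab^{s-j}u}\,b^s\abs{\nab^su}\ls Y_{s-1}Y_s.
\]
It remains to bound $\br{\p_3\p^\alpha u,\curl\p^\alpha u}$. Integration by parts shows that
\[
\br{\p_3V,\curl V'}+\br{\p_3V',\curl V}=0\quad\text{for real }V\in C^\infty(\bar\Omega)\text{ and }V'\in C_c^\infty(\Omega).
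\]
Thus $\br{\p_3V,\curl V}$ does not change when a compactly supported field is added to $V$. As $(1-\chi)u$ has compact support,
\[
\br{\p_3\p^\alpha u,\curl\p^\alpha u}=\br{\p_3\p^\alpha(\chi u),\curl\p^\alpha(\chi u)}=O(\ns{\chi u}_s).
\]
Summing over $\alpha$ gives \eqref{int}.
\end{proof}

The next estimate controls the first term on the right of \eqref{int}.

\begin{prop}\label{wall}
We have
\begin{equation}\label{wallest}
\frac{d}{dt}[w,w]+\frac14\ns{\chi u}_s\ls Y_{s-1}^2+\norm{u}_\rho\ns{u}_s.
\end{equation}
\end{prop}
\begin{proof}
Applying $P\chi$ to \eqref{proj}, we get
\[
\dt w+B(u,w)=L_1w+R_1+R_2,
\]
where $R_1=P\chi Lu-L_1P\chi u$ and $R_2=B(u,P\chi u)-P\chi B(u,u)$. By \eqref{T2} with $M=\chi I$, we have $\norm{R_2}_s\ls\norm{u}_\rho\norm{u}_s$.

To estimate $R_1$, write $Q(Ju+au)=\nab\pi$ with $\int_\Omega\pi=0$, and $Q(\chi u)=\nab\varphi$. Since $a_1\chi=a\chi$,
\[
R_1=P(\chi\nab\pi)-P(J+a_1)\nab\varphi=-P(\pi\nab\chi)-P(J+a_1)\nab\varphi.
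\]
The function $\varphi$ solves $\Delta\varphi=u\cdot\nab\chi$ with $\p_n\varphi=0$, so
\begin{equation}\label{phi}
\norm{\chi u-w}_s=\norm{\nab\varphi}_s\ls\norm{u}_{H^{s-1}(U)}\ls Y_{s-1}.
\end{equation}
The function $\pi$ solves $\Delta\pi=\diverge(Ju+au)$ and satisfies $\norm{\pi}_0\ls\norm{u}_0$. The support of $\nab\chi$ is a compact subset of $U$, so interior elliptic regularity gives
\[
\norm{\pi\nab\chi}_s\ls\norm{\Delta\pi}_{H^{s-2}(U)}+\norm{\pi}_0\ls Y_{s-1}.
\]
Thus $\norm{R_1}_s\ls Y_{s-1}$. Lemma \ref{lyap} now yields
\[
\frac{d}{dt}[w,w]+\ns{w}_s\ls Y_{s-1}\norm{w}_s+\norm{u}_\rho\ns{u}_s.
\]
We absorb $\frac12\ns{w}_s$ on the left and use \eqref{phi} to replace $w$ by $\chi u$.
\end{proof}

\subsection{Comparison estimates}

\begin{lem}\label{compare}
For fixed $K$ we have $\E_s\approx\ns{u}_s$. Moreover,
\begin{equation}\label{Ycomp}
Y_s\ls\norm{\sqrt a\,\nab^{s-1}\omega}_0+Y_{s-1}.
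\end{equation}
\end{lem}
\begin{proof}
The first assertion follows from \eqref{divcurl} and $0\le[w,w]\ls\ns{u}_s$. For the second, we apply \eqref{divcurl} with $j=s$ to $V=b^su=\sqrt au$, which is tangent to the wall. In a derivative of order $s$ of $V$, a term in which $i\ge1$ derivatives fall on $b^s$ is pointwise $O(b^{s-i}\abs{\nab^{s-i}u})$, and hence $O(Y_{s-1})$ in $L^2$. Up to such terms, $\nab^sV$, $\nab^{s-1}\curl V$ and $\nab^{s-1}\diverge V$ are equal to $b^s\nab^su$, $\sqrt a\,\nab^{s-1}\omega$ and $0$, respectively. This proves \eqref{Ycomp}.
\end{proof}

\begin{prop}\label{energy}
If $K$ is large enough, then
\begin{equation}\label{en}
\frac{d}{dt}\E_s+cY_s^2\ls\ns{u}_0+\norm{u}_\rho\,\E_s.
\end{equation}
For smooth solutions of $\dt u=Lu$ the same inequality holds without the last term. In particular \eqref{rough} holds.
\end{prop}
\begin{proof}
We add \eqref{L2}, \eqref{int} and $K$ times \eqref{wallest}, with $K$ so large that $\ns{\chi u}_s$ is absorbed. By Lemma \ref{compare} and $Y_{s-1}\le Y_s$,
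\[
\frac{d}{dt}\E_s+cY_s^2\ls Y_{s-1}Y_s+\norm{u}_\rho\,\E_s.
\]
Lemma \ref{interp} and Young's inequality give \eqref{en}, with a smaller $c$. The cubic terms in Propositions \ref{interior} and \ref{wall} come only from $B$, so they are absent for the linear equation. In that case we take $s=N$, integrate in time and use \eqref{L2}. This proves \eqref{rough} for smooth data, and the general case follows by density.
\end{proof}

\subsection{A priori estimates}

We now combine the two tiers.

\begin{thm}\label{apriori}
Let $u$ be a smooth solution of \eqref{proj} on $[0,T]$ such that
\begin{equation}\label{boot}
\norm{u(t)}_\rho\le(1+t)^{-17/16}\quad\text{for }0\le t\le T.
\end{equation}
Then $\G_{s,\theta}(T)\ls\norm{u_0}_s$ for every integer $s\ge5$ and every $0<\theta<1/2$.
\end{thm}
\begin{proof}
It is enough to consider $\theta\ge1/4$, so that $2\theta s\ge2$. Write
\[
\mathcal{A}=\sup_{0\le t\le T}\norm{u(t)}_s,\qquad\mathcal{D}=\sup_{0\le t\le T}(1+t)^{\theta s}\norm{u(t)}_0.
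\]
We use Duhamel's formula on $[t/2,t]$:
\[
u(t)=e^{tL/2}u(t/2)-\int_{t/2}^te^{(t-t')L}B(u,u)(t')\,dt'.
\]
The semigroup is a contraction on $H^0_\sigma$, and $\norm{B(u,u)}_0\ls\norm{u}_\rho\norm{u}_0$. Hence Theorem \ref{lindecay} and \eqref{boot} give
\[
(1+t)^{\theta s}\norm{u(t)}_0\le C\mathcal{A}+C(1+t)^{-1/16}\mathcal{D}.
\]
Fix $t_0$ so that the coefficient of $\mathcal{D}$ is at most $1/2$ for $t\ge t_0$. For $t\le t_0$ the left side is at most $(1+t_0)^{\theta s}\mathcal{A}$. It follows that
\begin{equation}\label{DA}
\mathcal{D}\ls\mathcal{A}.
\end{equation}

Next, \eqref{boot} gives $\int_0^T\norm{u}_\rho\le16$. We apply Gronwall's inequality to \eqref{en} and split the time integral at an arbitrary $T_1\ge1$. Using \eqref{L2} before $T_1$ and \eqref{DA} after it, we obtain
\[
\mathcal{A}^2\ls\ns{u_0}_s+\int_0^T\ns{u}_0\ls\ns{u_0}_s+T_1\ns{u_0}_0+T_1^{-1}\mathcal{A}^2,
\]
with constants independent of $T_1$. Taking $T_1$ large gives $\mathcal{A}\ls\norm{u_0}_s$, and \eqref{DA} finishes the proof.
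\end{proof}

\subsection{Global well-posedness: the proof of Theorem \ref{gwp}}

\begin{proof}[Proof of Theorem \ref{gwp}]
Suppose first that $u_0\in H^\infty_\sigma$ and $\norm{u_0}_5\le\delta_1$, and let $u$ be the solution from Lemma \ref{local}. On any interval $[0,T]$ where \eqref{boot} holds, Theorem \ref{apriori} and the inequality $\norm{u}_r\ls\norm{u}_0^{1-r/s}\norm{u}_s^{r/s}$ give \eqref{decay}. With $s=5$, $r=\rho$ and $\theta=17/36$, this reads
\[
\norm{u(t)}_\rho\le C\delta_1(1+t)^{-17/16}.
\]
We fix $\delta_1=\delta_1(\Omega,a)$ so small that \eqref{boot} holds strictly at $t=0$ and $C\delta_1\le1/2$. By continuity, \eqref{boot} then holds on all of $[0,T^*)$. Hence $\norm{u}_5$ is bounded and $T^*=\infty$. Theorem \ref{apriori} now gives \eqref{decay} for all $s$ and $\theta$, with no further smallness.

For $u_0\in H^s_\sigma$ we use the approximation argument of Bona and Smith \cite{BS}. Extend $u_0$ to $\R^3$ by an operator that is bounded on all the Sobolev spaces, truncate to frequencies $\abs\xi\le2^j$, restrict to $\Omega$ and apply $P$. This produces $u_0^j\in H^\infty_\sigma$, $j\ge0$, converging to $u_0$ in $H^s$, with $\|u_0^j\|_5\ls\norm{u_0}_5$ and
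\[
\sum_{j\ge0}\Big(2^{2js}\|u_0^{j+1}-u_0^j\|_0^2+2^{-2j}\|u_0^j\|_{s+1}^2\Big)<\infty.
\]
We choose $\delta_0$ so that $\|u_0^j\|_5\le\delta_1$ for all $j$; this choice does not involve $s$. The corresponding solutions $u^j$ are global and satisfy \eqref{boot}. Let $h^j=u^{j+1}-u^j$. By \eqref{stab}, and by \eqref{decay} at the level $s+1$,
\[
\sum_{j\ge0}\sup_{t\ge0}\Big(2^{2js}\|h^j(t)\|_0^2+2^{-2j}\|h^j(t)\|_{s+1}^2\Big)<\infty.
\]
Since $H^s=(L^2,H^{s+1})_{s/(s+1),2}$, the $J$-method of real interpolation \cite{BL} gives
\[
\Big\|\sum_{j=j_1}^{j_2}h^j\Big\|_s^2\ls\sum_{j=j_1}^{j_2}\Big(2^{2js}\|h^j\|_0^2+2^{-2j}\|h^j\|_{s+1}^2\Big).
\]
Thus $u^j$ converges in $H^s$, uniformly on $[0,\infty)$. The limit $u\in C([0,\infty);H^s_\sigma)$ solves \eqref{proj} and satisfies \eqref{decay}. Each $\|u^j(t)\|_s$ tends to zero as $t\to\infty$, by \eqref{decay} at the level $s+1$, and therefore so does $\norm{u(t)}_s$. Uniqueness follows from \eqref{stab}.
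\end{proof}

\subsection{The inviscid limit: the proof of Theorem \ref{inviscid}}

On bounded time intervals the argument below is standard; see Iftimie and Planas \cite{IP}, and Iftimie and Sueur \cite{IS} for the rate $\nu^{3/4}$. The decay \eqref{decay} makes it uniform in time.

\begin{proof}[Proof of Theorem \ref{inviscid}]
By \eqref{decay} with $s=5$ and $\theta=17/36$,
\begin{equation}\label{integrable}
\int_0^\infty\big(\norm{u}_\rho+\norm{u}_2+\norm{u}_2^{4/3}\big)\,dt\ls1.
\end{equation}
The viscous term in \eqref{ns} corresponds to $\nu$ times the form
\[
\mathfrak{d}(V,V'):=\tfrac12\br{\mathbb{D}V,\mathbb{D}V'}+\gamma\int_{\p\Omega}V\cdot V'.
\]
Let $z=u^\nu-u$. Since $u\in C^1([0,\infty);H^4_\sigma)$, it is an admissible test function for \eqref{ns}. We combine the resulting identity with the energy inequality for $u^\nu$ and with \eqref{proj}. The Coriolis terms cancel and the friction has a good sign, so
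\[
\tfrac12\ns{z(t)}_0+\nu\int_0^t\mathfrak{d}(z,z)\le\tfrac12\ns{z(0)}_0-\int_0^t\br{z\cdot\nab u,z}-\nu\int_0^t\mathfrak{d}(u,z).
\]
Integration by parts gives
\[
\mathfrak{d}(u,z)=-\br{\Delta u,z}+\int_{\p\Omega}(\mathbb{D}u\,n+\gamma u)\cdot z.
\]
By the trace inequality, Korn's inequality $\norm{z}_1\ls\norm{z}_0+\norm{\mathbb{D}z}_0$ and Young's inequality,
\[
\abs{\mathfrak{d}(u,z)}\le\tfrac12\ns{\mathbb{D}z}_0+C\norm{u}_2\norm{z}_0+C\norm{u}_2^{4/3}\norm{z}_0^{2/3}.
\]
The number $\mathcal{Z}=\sup_{t\ge0}\norm{z(t)}_0$ is finite by the energy inequality. Gronwall's inequality and \eqref{integrable} now yield
\[
\mathcal{Z}^2\ls\ns{z(0)}_0+\nu\mathcal{Z}+\nu\mathcal{Z}^{2/3},
\]
and \eqref{rate} follows from Young's inequality.
\end{proof}

\subsection{Optimality of the decay rate}

We close by showing that the exponent $1/2$ cannot be exceeded.

\begin{thm}\label{sharp}
Assume \eqref{hyp}, and assume that $a$ vanishes on a ball $\mathcal{O}\subset\Omega$. Let $s\ge5$ be an integer and $0\le r\le s$. Suppose that a function $h$ satisfies $\norm{u(t)}_r\le h(t)\norm{u_0}_s$ for all $t\ge0$ and all solutions of \eqref{euler} with $u_0\in H^\infty_\sigma$ sufficiently small in $H^s$. Then
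\[
h(t)\gtrsim(1+t)^{-(s-r)/2}\quad\text{for all }t\ge0.
\]
\end{thm}
\begin{proof}
Let $u^\ep$ be the solution with data $\ep u_0$. Duhamel's formula and \eqref{decay} show that $\ep^{-1}u^\ep(t)\to e^{tL}u_0$ in $L^2$ as $\ep\to0$. By weak lower semicontinuity,
\begin{equation}\label{linh}
\norm{e^{tL}u_0}_r\le h(t)\norm{u_0}_s
\end{equation}
for all real $u_0\in H^\infty_\sigma$, and hence for complex $u_0$ as well.

Fix a nonzero $\psi\in C_c^\infty(\mathcal{O})$. For large $k$, put $\Phi=k^{-2}\psi e^{ikx_3}$ and
\[
v_k=\big(\p_3^2\Phi,\ i\p_3^2\Phi,\ -(\p_1+i\p_2)\p_3\Phi\big),\qquad q_k=i(\p_1+i\p_2)\Phi.
\]
Then $\diverge v_k=0$ and $av_k=0$. The fields $e^{-ikx_3}v_k$ are bounded in $C_c^\infty(\mathcal{O})$ and converge to $-\psi\,(1,i,0)$. Hence
\[
\norm{v_k}_0\approx1,\qquad\norm{v_k}_s\ls k^s,\qquad\abs{\br{V,v_k}}\ls k^{-r}\norm{V}_r\quad\text{for }V\in H^r.
\]
A direct computation gives $iv_k+Jv_k+\nab q_k=(\p_1q_k,\p_2q_k,0)$. Thus $\norm{(i-L)v_k}_0\ls k^{-2}$, and so
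\[
\norm{e^{tL}v_k-e^{it}v_k}_0\ls tk^{-2}.
\]
Given $t$, we take $k=k_0(1+t)^{1/2}$ with $k_0$ a large constant. Then, by \eqref{linh},
\[
1\ls\abs{\br{e^{tL}v_k,v_k}}\ls k^{-r}\norm{e^{tL}v_k}_r\ls k^{s-r}h(t),
\]
which is the assertion.
\end{proof}

\end{document}
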